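\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Bock}{\operatorname{Bock}}
\newcommand{\Haar}{\mathrm{Haar}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Finite Order Knots and Algebraic Amphicheirality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gordon asked whether every knot of order two in the concordance group is
concordant to an amphicheiral knot. In high dimensions the answer is no, for
algebraic reasons. We prove that in the classical dimension finite order forces
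an algebraic form of amphicheirality. Away from cyclotomic factors, the
algebraic concordance class of any knot of finite topological concordance order
is a sum of forms, each reversed by a symmetry that has finite order modulo the
deck transformation. This gives a test for infinite order that uses only the
Alexander polynomial and applies to knots of algebraic order two. For example,
every knot with Alexander polynomial $3t^2-7t+3$ generates an infinite cyclic
direct summand of the concordance group.
\end{abstract}

\section{Introduction}

All known torsion in the knot concordance group comes from negative
amphicheiral knots, and Gordon \cite{G} asked whether these account for every
element of order two. Coray and Michel \cite{CM} showed that they do not in high
dimensions. Their reason is algebraic. A class has order at most two in Levine's
algebraic concordance group as soon as its form is reversed by some automorphism
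$g$ commuting with the deck transformation $t$. An automorphism that comes from
a symmetry of a knot is much more special: for a strongly negative amphicheiral
knot one has $g^2=t$. Thus a genus one Seifert form with Alexander polynomial
$3t^2-7t+3$ has algebraic order two, but no knot with this form is concordant to
a negative amphicheiral knot; see \cite[Section 9]{L2}. A classical knot of
order two with such a form would answer Gordon's question negatively.

We show that there is no such knot. Call a form \emph{virtually amphicheiral} if
it is reversed by an automorphism $g$ that commutes with $t$ and satisfies
$g^a=t^b$ for some integers $a\ge1$ and $b$. Let $\cC$ be the topological
(locally flat) concordance group. The main theorem, which therefore also applies
to knots of finite smooth order, is the following.

\begin{thm}\label{main}
Let $K$ be a knot of finite order in $\cC$, or more generally a knot on which
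every homomorphism $\cC\to\Z$ vanishes. For every irreducible symmetric
polynomial $f$ that is not cyclotomic, the $f$--primary part of the algebraic
concordance class of $K$ is represented by an orthogonal sum of virtually
amphicheiral forms.
\end{thm}

\begin{cor}\label{poly}
Suppose that an irreducible symmetric polynomial $f$ has odd exponent in
$\Delta_K$, that $f(t^2)$ and $f(-t^2)$ are irreducible over $\Q$, and that $f$
is irreducible over $\Q(i)$. Then $K$ has infinite order in $\cC$. If the
exponent is one, $K$ generates a direct summand of $\cC$.
\end{cor}

The three irreducibility conditions hold whenever $f$ has a real root and the
absolute value of its leading coefficient is not a square. In degree two the
result is sharp.

\begin{cor}\label{quad}
A polynomial of degree two is the Alexander polynomial of a knot of finite order
in $\cC$ if and only if it is the Alexander polynomial of a slice knot or of a
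negative amphicheiral knot.
\end{cor}

Theorem \ref{main} does not settle Gordon's question. It says nothing about
algebraically slice knots, such as those of \cite{L1}, or about the cyclotomic
part of the algebraic concordance class. Also, the relation $g^a=t^b$ is weaker
than $g^2=t$.

The closest earlier results are those of Livingston and Naik \cite{LN1,LN2}, who
found Seifert forms of algebraic order four all of whose knots have infinite
order. We use their idea of reducing Casson--Gordon signatures modulo $\Z$. In
algebraic order two, infinite order has been proved for particular knots and
families by computing invariants of those knots; see for instance \cite{T,Le}.
To our knowledge no Seifert form of algebraic order two was previously known to
force infinite order. Corollary \ref{poly} may be compared with the
factorization of $\Delta_K(t^2)$ for strongly negative amphicheiral knots, due
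to Hartley and Kawauchi \cite{HK}.

In the proof the Casson--Gordon signatures \cite{CG} of all the cyclic covers
are assembled into one continuous function on a space of $t$--invariant
measures, carried by the character group of the Alexander module. This function
determines the form, and for a knot of finite order it is reversed by some $g$.
A rigidity argument, in the spirit of Furstenberg's theorem on multiplication by
$2$ and $3$, shows that the function cannot be invariant under an automorphism
that is multiplicatively independent of $t$.

\section{Amphicheirality of forms}\label{forms}

Fix an irreducible symmetric polynomial $f\in\Z[t]$ whose roots are not roots of
unity, and let $\alpha$ be a root. A \emph{module} will be a finite dimensional
$\Q[t^{\pm1}]$--module annihilated by a power of $f$. Maps of modules commute
with $t$.

We regard an element $\omega\in\Lambda^2A$ as a skew form on the dual of the
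module $A$. A \emph{form} is a module $A$ with a nonsingular $t$--invariant
$\omega\in\Lambda^2A$. Its inverse is a symplectic form on $A$ itself, and the
words isotropic, Lagrangian and orthogonal refer to this. If $P\subset A$ is an
isotropic submodule, then the image of $\omega$ in $\Lambda^2(A/P)$ lies in
$\Lambda^2(P^\perp/P)$. It makes $P^\perp/P$ a form, Witt equivalent to $A$. An
automorphism $g$ \emph{reverses} the form if $g_*\omega=-\omega$.

For each knot $K$, let $M_K$ be its $0$--surgery and fix a capped Seifert
surface $F\subset M_K$. Let $A_K$ be the $f$--primary summand of the first
rational homology of the infinite cyclic cover. Evaluating cup products on a
lift of $F$ defines $\omega_K\in\Lambda^2A_K$, which is nonsingular by Milnor
duality \cite{Mi}. The Witt class of $(A_K,\omega_K)$ is the $f$--primary part
of the algebraic concordance class of $K$ \cite{Lv1,Mi}.

\begin{lemma}\label{simple}
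If $g$ reverses the form $V$, then $V$ is Witt equivalent to an orthogonal sum
of forms reversed by $g$, each of which is isomorphic to a simple quotient of
the $\Q[t^{\pm1},g^{\pm1}]$--module $V$.
\end{lemma}

\begin{proof}
Let $Q$ be a maximal isotropic subspace invariant under $t$ and $g$. Every
invariant subspace of $Q^\perp/Q$ is nonsingular, so $Q^\perp/Q$ is an
orthogonal sum of simple ones. Over a commutative ring, each composition factor
of a module of finite length is also a quotient.
\end{proof}

\begin{lemma}\label{squares}
If an orthogonal sum of virtually amphicheiral forms has dimension an odd
multiple of $\deg f$, then one of $-1,\alpha,-\alpha$ is a square in
$\Q(\alpha)$.
\end{lemma}

\begin{proof}
The parity of $\dim/\deg f$ is a Witt invariant. By Lemma \ref{simple} we may
therefore assume that the form is one dimensional over a field $E=\Q(t,g)$ of
odd degree over $\Q(t)=\Q(\alpha)$. Taking adjoints is an involution of $E$ with
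$\bar\alpha=\alpha^{-1}$ and $g\bar g=-1$. The norm $u\in\Q(\alpha)$ of $g$
satisfies $u\bar u=-1$, and a positive power of $u$ is a power of $\alpha$.

The group $U=\langle-1,\alpha,u\rangle$ has rank one and cyclic torsion, so
$U/U^2$ has order four. If none of $-1,\alpha,-\alpha$ is a square, then $-1$
and $\alpha$ generate $U/U^2$, and the finite group
$U/\langle-1,\alpha\rangle$ has odd order. But $w\mapsto w\bar w$ is a
homomorphism on this group that takes the value $-1$.
\end{proof}

\section{Casson--Gordon invariants of measures}

For a closed oriented $3$--manifold $\Sigma$ and a character
$\chi\colon H_1(\Sigma)\to U(1)$, let $\rho(\Sigma,\chi)$ be the
Atiyah--Patodi--Singer invariant. For $\chi$ of finite order it is, up to sign,
the Casson--Gordon signature. We write $b(\,\cdot\,;\chi)$ and
$b(\,\cdot\,;\F_p)$ for the total dimension of homology with the indicated
coefficients. Only the following standard properties are needed.

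\begin{prop}\label{rho}
\begin{enumerate}
\item If $(\Sigma,\chi)$ bounds a compact oriented topological $4$--manifold
$(Z,\chi)$, then $\rho(\Sigma,\chi)=\sign Z-\sign_\chi Z$.
\item The function $\rho(\Sigma,\cdot)$ is locally constant modulo $\Z$, and
$|\rho(\Sigma,\chi')-\rho(\Sigma,\chi)|\le b(\Sigma;\chi)$ for all $\chi'$
sufficiently near $\chi$. It is a bounded Borel function.
\item If $m$ is odd and $\chi=e^{2\pi ix/m}$ with $x\in H^1(\Sigma;\Z/m)$, then
$\rho(\Sigma,\chi)\equiv\pm\frac2m(x\cup\Bock x)[\Sigma]$ modulo $\Z$, with a
universal sign.
\item If $\Sigma^{(k)}$ is the $k$--fold cyclic cover defined by
$\epsilon\in H^1(\Sigma;\Z)$, then
$\rho(\Sigma^{(k)},\chi)=\sum_{z^k=1}
\bigl(\rho(\Sigma,\chi z^\epsilon)-\rho(\Sigma,z^\epsilon)\bigr)$.
\end{enumerate}
\end{prop}

\begin{proof}
See \cite{APS} for (1) in the smooth case and for (4). A topological
$4$--manifold becomes smoothable after connected sum with a closed simply
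connected one \cite{FQ}, and this does not change the difference of signatures.
For (2) see \cite[Section 2]{Lv2}; the jumps come from eigenvalues of the odd
signature operator that vanish at $\chi$. By (1), both sides of (3) are
homomorphisms on $\Omega_3(B\Z/m)=\Z/m$. This group is generated by $L(m,1)$,
for which $\rho=\pm(1-2/m)$.
\end{proof}

\medskip\noindent\textbf{Tame characters.}
Let $\hat A$ be the compact connected group of all characters of the discrete
group $A$. Elements $\xi$ of the group ring $\C[A]$ are functions on $\hat A$.
Call $\chi\in\hat A$ \emph{tame} if $\xi(\chi)\ne0$ for every $\xi\in\Z[A]$ with
$\xi(1)=1$. (This condition appears in \cite{Lv2}. In the language of
\cite{CNT}, $\chi$ is not a concordance root.) Equivalently, there is a prime
$p$ such that $\xi(\chi)=0$ implies $p\mid\xi(1)$ for all $\xi\in\Z[A]$.
Applying this to minors of boundary matrices gives
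\begin{equation}\label{betti}
b(Z;\chi)\le b(Z;\F_p)
\end{equation}
for every finite complex $Z$ mapping to $K(A,1)$. Characters whose values are
$p$--power roots of unity are tame.

Let $\cM(A)$ be the set of $t$--invariant Borel probability measures on $\hat A$
that are carried by the tame characters. Give it the weak topology, which is
that of pointwise convergence of the Fourier transforms
$\hat\mu(a)=\int\chi(a)\,d\mu$. It contains the point mass $\delta_1$ at the
trivial character. A module map $q\colon A\to A'$ induces
$q^*\colon\cM(A')\to\cM(A)$.

If $B\subset A$ is a submodule and $\mu\in\cM(B)$, its \emph{Haar extension} to
$\hat A$ is uniform on the fibers of $\hat A\to\hat B$. Its Fourier transform is
$\hat\mu$ on $B$ and zero elsewhere. It belongs to $\cM(A)$. Indeed, let
$\chi\in\hat B$ be tame, with associated prime $p$, and let $\xi\in\Z[A]$ have
$\xi(1)=1$. Write $\xi=\sum\xi_s[s]$, with $\xi_s\in\Z[B]$ and the $s$ in
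distinct cosets of $B$. Some $\xi_s(1)$ is prime to $p$, so $\xi_s(\chi)\ne0$.
Thus $\xi$ is a nonzero trigonometric polynomial on the connected fiber over
$\chi$, and is nonzero almost everywhere on it. There are only countably many
$\xi$.

For $\mu\in\cM(A)$, let $\mu^B$ be the Haar extension of its restriction to $B$.
Then $(\mu^B)^{B'}=\mu^{B\cap B'}$, and $\mu^0$ is Haar measure.

\medskip\noindent\textbf{The invariant.}
A \emph{marked manifold} $(M,\varphi)$ over $A$ is a finite disjoint union of
manifolds $\pm M_K$ with a $t$--equivariant homomorphism
$\varphi\colon H_1(M_\infty;\Z)\to A$. Here $M_\infty$ is the infinite cyclic
cover. With $F\subset M$ the union of the chosen surfaces, put
\[\omega(M,\varphi)=\varphi_*[F]\in H_2(A)=\Lambda^2A.\]
Since $t-1$ is invertible on $A$, the marking determines a homotopy class of
maps $M\to K(A\rtimes\Z,1)$, and so an equivariant map $M_\infty\to K(A,1)$.

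The surface $F$ need not bound over $A$. We therefore form
\[M^\sharp=(M,2\varphi)\sqcup4(-M,\varphi).\]
Its surface $F^\sharp$ represents $4\omega-4\omega=0$ in
$H_2(A)=\Omega_2(K(A,1))$, so it bounds a compact $3$--manifold $Y$ over $A$.
Let $\Sigma_n$ be the part of $M^\sharp_\infty$ between $F^\sharp$ and
$t^nF^\sharp$, closed up with $Y$ and $t^nY$. Set
$\sigma_n(\chi)=\rho(\Sigma_n,\chi)$ for $\chi\in\hat A$.

We use the following \emph{gluing estimate}. Suppose that a closed
$3$--manifold contains disjoint copies of $Y$ and $-Y$ with matching
coefficients. Deleting them and identifying the resulting boundaries changes
$\rho$ by at most a constant depending only on $Y$. This follows from
Proposition \ref{rho}(1): the cobordism is obtained from a product by attaching
$Y\times I$, so its intersection form, twisted or not, has rank at most the
number of cells of $Y$. In particular
\[|\sigma_{m+n}(\chi)-\sigma_m(\chi)-\sigma_n(\chi\circ t^m)|\le C\]
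for a constant $C$. Integrating, we see that for $\mu\in\cM(A)$ the limit
\begin{equation}\label{beta}
\beta(M,\varphi)(\mu)=\lim_{n\to\infty}\frac1n\int\sigma_n\,d\mu
\end{equation}
exists, and differs from the $n$th term by at most $C/n$. Replacing $Y$ by $Y'$
changes $\sigma_n$ by a bounded amount, by the gluing estimate and the
boundedness of $\rho(Y\cup-Y',\cdot)$. So $\beta$ is independent of $Y$.

For a function $\beta$ on $\cM(A)$ and a map $q\colon A\to A'$, put
$q_*\beta=\beta\circ q^*$. The invariants $\beta$ and $\omega$ are additive
under disjoint union, change sign with the orientation, and commute with $q_*$.
Also $\beta(\delta_1)=0$. We write $\beta_K$ for the invariant of $M_K$ with its
natural marking over $A_K$.

\begin{prop}\label{cont}
The function $\beta(M,\varphi)$ is continuous on $\cM(A)$.
\end{prop}

\begin{proof}
The numbers $b(M_\infty;\F_p)$ are bounded independently of $p$. By the
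Mayer--Vietoris sequence, $b(\Sigma_n;\F_p)\le C'$ for all $n$ and $p$. By
\eqref{betti} and Proposition \ref{rho}(2), the upper and lower semicontinuous
envelopes of $\sigma_n$ are within $C'$ of $\sigma_n$ at each tame character. If
$\mu_k\to\mu$ in $\cM(A)$, it follows that
$\limsup_k|\beta(\mu_k)-\beta(\mu)|\le(2C+C')/n$ for every $n$.
\end{proof}

\begin{prop}\label{slice}
If $K_1\#\cdots\#K_r$ is slice, there is a Lagrangian submodule
$L\subset\bigoplus A_{K_i}$ such that $\sum_i\iota_{i*}\beta_{K_i}=0$, where
$\iota_i\colon A_{K_i}\to(\bigoplus_j A_{K_j})/L$ is the natural map.
\end{prop}

\begin{proof}
Joining the manifolds $M_{K_i}\times I$ by copies of $S^1\times D^2\times I$,
attached along meridians, gives a cobordism from $M=\bigsqcup M_{K_i}$ to the
$0$--surgery on the connected sum. Attach the exterior of a slice disk to obtain
$W$ with $\partial W=M$ and $H_1(W)=\Z$. Each piece is acyclic over $\F_p(t)$
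for every prime $p$, and hence so is $W$. The chain complex of $W_\infty$ is
equivalent to a finite free complex over $\Z[t^{\pm1}]$, so $b(W_\infty;\F_p)$
is bounded, independently of $p$, in terms of the degrees of its minors.

Let $A$ be the $f$--primary part of $H_1(W_\infty;\Q)$. By Milnor duality the
kernel $L$ of $\bigoplus A_{K_i}\to A$ is Lagrangian. By transversality
\cite{FQ}, $F$ bounds a $3$--manifold in $W$ dual to the generator of $H^1(W)$.
Use five copies of it for $Y$. Then $\Sigma_n$ bounds five copies of the union
of $n$ consecutive fundamental domains of $W_\infty$. By the Mayer--Vietoris
sequence and \eqref{betti}, the Betti numbers of this $4$--manifold at tame
characters, including the trivial one, are bounded independently of $n$. So
$\sigma_n$ is uniformly bounded on tame characters, and $\beta$ vanishes on
$\cM(A)$. Finally, $(\bigoplus A_{K_i})/L$ is a submodule of $A$, and every
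measure in $\cM((\bigoplus A_{K_i})/L)$ has a Haar extension in $\cM(A)$.
\end{proof}

\section{The invariant determines the form}

Let $p$ be an odd prime not dividing the leading coefficient of $f$. The closure
$T$ of $\langle t\rangle$ in $GL(A\otimes\Q_p)$ is then compact. A linear map
$x\colon A\to\Q_p$ defines a tame character $\chi_x=e^{2\pi ix}$, by way of
$\Q_p/\Z_p\subset\Q/\Z$, where $\Z_p$ denotes the $p$--adic integers. Let
$\mu_x\in\cM(A)$ be the distribution of $\chi_{x\circ s}$ for $s$ uniform in
$T$.

\begin{prop}\label{key}
Let $(M,\varphi)$ be a marked manifold over $A$, with invariants $\beta$ and
$\omega$. If $\beta(\mu_x)=0$ for all $x\in\Hom(A,\Q_p)$, then $\omega=0$.
\end{prop}

\begin{proof}
Suppose that $\omega\ne0$. We first find characters whose signatures have large
denominators. Let $A_0$ be the image of $\varphi$, and choose a $t$--invariant
$\Z_p$--lattice in $A\otimes\Q_p$ containing $A_0$. For some $N_0\ge1$ we have
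$t^{N_0}=\exp(pS)$, where $S$ is an endomorphism of the lattice. Since $\alpha$
is not a root of unity, $S$ is invertible over $\Q_p$. Since $t$ preserves
$\omega$, the nonzero bilinear form $\omega(x,y\circ S)$ is symmetric. So there
is an $x$, integral on the lattice, with $\omega(x,x\circ S)\ne0$.

For $k\ge1$ put $m=p^k$ and $N=N_0p^{k-1}$. Then $t^N=1+mS_k$, with $S_k$
integral and $S_k\to S$. Put $y=x\circ S_k$. The reductions of $x$ and $y$
modulo $m$ extend to homomorphisms
$\bar x,\bar y\colon A_0\rtimes\langle t^N\rangle\to\Z/m$ that vanish on $t^N$.
Let $\epsilon$ be the projection of this group to $\Z$. Since
$x\circ t^{jN}\equiv x+jmy$ modulo $m^2$, we have
$\Bock\bar x=\pm\epsilon\cup\bar y$. On the $N$--fold cyclic cover $M'$ of $M$
this gives
\[(\bar x\cup\Bock\bar x)[M']\equiv\pm\omega(x,y)\pmod m.\]
Let $\chi=e^{2\pi i\bar x/m}$, and let $\ell\in\frac1m\Z/\Z$ be the class of
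$\rho(M',\chi)$. By Proposition \ref{rho}(3), the order of $\ell$ tends to
infinity with $k$, and $\rho(M',\chi^c)\equiv c^2\ell$ for all $c\in\Z$.

Next define, with $z=e^{2\pi i\theta}$,
\[R(c)=\int_0^1\bigl(\rho(M',\chi^cz^\epsilon)-\rho(M',z^\epsilon)\bigr)\,d\theta.\]
The twisted homology $H_*(M_\infty;\chi^c)$ is defined over $\Q(e^{2\pi i/m})$.
Its dimension is at most a constant $D$ independent of $k$ and $c$, by
\eqref{betti} applied to unions of consecutive fundamental domains. Let $E_c$
consist of the eigenvalues of $t^{\pm N}$ on this space and on
$H_*(M_\infty;\Q)$. By the Wang sequence, $b(M';\chi^cz^\epsilon)$ and
$b(M';z^\epsilon)$ are at most $2D$, and vanish for $z\notin E_c$. By
Proposition \ref{rho}(2) the integrand is a step function with values in
$c^2\ell+\Z$. Its jumps occur in $E_c$ and have size at most $8D$.

In computing $\beta$ we may choose $Y$ over $A_0$, since multiplication by $2$
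acts as $4$ on $H_2(A_0)=\Lambda^2A_0$. The gluing estimate compares
$\Sigma_{nN}$ with the $nN$--fold cyclic cover of $M^\sharp$. Letting
$n\to\infty$ in Proposition \ref{rho}(4), we find
\[R(2c)-4R(c)=N\beta(\mu_{cx/m})=0.\]
As $R(c)$ depends only on $c$ modulo $m$, it is bounded, and so $R(c)=0$ for all
$c$.

Let $\Pi_c$ be the set of products $\prod_{e\in E_c}e^{n_e}$ with integer
exponents $|n_e|\le8D$. Its cardinality is bounded independently of $k$.
Integrating the step function and using $R(c)=0$ gives
$e^{2\pi ic^2\ell}\in\Pi_c$. For $c$ prime to $p$, choose an automorphism of
$\overline\Q$ that raises $m$th roots of unity to the power $c$. It carries
$E_1$ onto $E_c$, and hence $\Pi_1$ onto $\Pi_c$. Applying its inverse, we find
that $e^{2\pi ic\ell}\in\Pi_1$ for every $c$ prime to $p$. For large $k$ this
gives $\Pi_1$ too many elements.
\end{proof}

\begin{cor}\label{support}
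Let $B\subset A$ be a submodule. If $\beta(\mu_x)$ depends only on $x|_B$, then
$\omega\in\Lambda^2B$.
\end{cor}

\begin{proof}
Let $q\colon A\to A/B$ be the projection. Apply Proposition \ref{key} to the
marked manifold $(M,(\varphi,q\varphi))\sqcup(-M,(\varphi,0))$ over
$A\oplus A/B$. It gives $\omega(x+yq,x'+y'q)=\omega(x,x')$ for all $x,x',y,y'$.
So $\omega(yq,\cdot)=0$ for all $y$.
\end{proof}

\section{Building blocks and concordance homomorphisms}

A \emph{decoration} of a module $A$ is a function $\beta\colon\cM(A)\to\R$. It
is \emph{supported} on a submodule $B$ if $\beta(\mu)=\beta(\mu^B)$ for all
$\mu$. By means of Haar extension, a decoration of $A$ restricts to a decoration
of any submodule. If decorations $\beta_i$ are supported on $B_i$ and
$\sum\beta_i=0$, then evaluating at $\mu^{B_i}$ gives
\begin{equation}\label{meet}
\beta_i(\mu)=-\sum_{j\ne i}\beta_j(\mu^{B_i\cap B_j}).
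\end{equation}
In particular $\beta_i$ is supported on $\sum_{j\ne i}B_i\cap B_j$.

Call an isotropic submodule $P\subset A_K$ \emph{admissible} if the image of
$\beta_K$ on $A_K/P$ is supported on $P^\perp/P$. The zero submodule is
admissible. For each knot choose a maximal admissible $P_K$, and put
$V_K=P_K^\perp/P_K$. This is a form Witt equivalent to $A_K$, and it has a
decoration which we still call $\beta_K$. Corollary \ref{support}, applied over
$A_K/P_K$, shows that
\begin{equation}\label{full}
\beta_K\text{ is not supported on any proper submodule of }V_K.
\end{equation}

Put $\beta_K^\circ=\beta_K-\beta_K(\Haar)$. A \emph{splitting} of $V_K$ is a
direct sum decomposition into submodules $B_s$ such that
$\beta^\circ_K(\mu)=\sum_s\beta_K^\circ(\mu^{B_s})$ for all $\mu$. Given two
splittings $\{B_s\}$ and $\{B'_u\}$, we have
\[\beta_K^\circ(\mu)=\sum_{s,u}\beta_K^\circ(\mu^{B_s\cap B'_u}).\]
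By \eqref{full} the submodules $B_s\cap B_u'$ span $V_K$, so they form a
splitting. There is therefore a unique finest splitting. Its nonzero summands,
decorated by $\beta_K^\circ$, are the \emph{blocks} of $K$.

Let $\tau$ be an isomorphism class of decorated modules, and let $-\tau$ be the
class obtained by negating the decoration. Define $m_\tau(K)$ to be the number
of blocks of $K$ of type $\tau$ minus the number of type $-\tau$.

\begin{thm}\label{hom}
Each $m_\tau$ defines a homomorphism $\cC\to\Z$.
\end{thm}

\begin{proof}
It is enough to show that $\sum m_\tau(K_i)=0$ whenever $K_1\#\cdots\#K_r$ is
slice. Write $P_i,V_i,\beta_i$ for the data of $K_i$, let $P=\bigoplus P_i$, and
let $L$ be given by Proposition \ref{slice}. Then $L'=((L+P)\cap P^\perp)/P$ is
a Lagrangian in $\bigoplus V_i$. The quotient $U=(\bigoplus V_i)/L'$ is a
submodule of $(\bigoplus A_{K_i})/(L+P)$. Pushing forward the relation of
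Proposition \ref{slice} gives $\sum q_{i*}\beta_i=0$ on $U$, where
$q_i\colon V_i\to U$ are the natural maps.

We claim that $q_i$ is injective. Its kernel $Q_i=L'\cap V_i$ is isotropic, and
the projection of $L'$ to $V_i$ is $Q_i^\perp$. Hence
\[q_i(V_i)\cap\sum_{j\ne i}q_j(V_j)=q_i(Q_i^\perp).\]
By \eqref{meet}, $q_{i*}\beta_i$ is supported on $q_i(Q_i^\perp)$. Thus the
preimage of $Q_i$ in $P_i^\perp$ is admissible, and $Q_i=0$ by maximality.

Regard the $V_i$ as submodules of $U$, and put $V_{ij}=V_i\cap V_j$. By
\eqref{meet} and \eqref{full}, $V_i=\sum_{j\ne i}V_{ij}$. To see that this sum
is direct, order the indices in any way, and set $V_i^<=\sum_{j<i}V_{ij}$ and
$V_i^>=\sum_{j>i}V_{ij}$. Adding the $V_i$ one at a time, in increasing and then
in decreasing order, gives
\[\dim U\le\sum_i(\dim V_i-\dim V_i^<),\qquad
  \dim U\le\sum_i(\dim V_i-\dim V_i^>).\]
Since $L'$ is Lagrangian, $2\dim U=\sum\dim V_i$. It follows that
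$\sum(\dim V_i^<+\dim V_i^>)\le\sum\dim V_i$. But $V_i^<+V_i^>=V_i$, so
$V_i^<\cap V_i^>=0$ for each $i$. Using an order that begins with $j,i$ shows
that $V_{ij}$ meets $\sum_{k\ne i,j}V_{ik}$ trivially. Hence
$V_i=\bigoplus_{j\ne i}V_{ij}$.

Haar measure on $\hat U$ restricts to Haar measure on each $\hat V_i$, so
$\sum\beta_i^\circ=0$, and \eqref{meet} holds for the $\beta_i^\circ$.
Substituting $\mu^{V_{ij}}$ for $\mu$ there gives
$\beta_i^\circ(\mu^{V_{ij}})=-\beta_j^\circ(\mu^{V_{ij}})$. Equation
\eqref{meet} now says that the $V_{ij}$ form a splitting of $V_i$. The blocks of
$K_i$ in $V_{ij}$ are thus the negatives of the blocks of $K_j$ in $V_{ij}$, and
their contributions to $\sum m_\tau(K_i)$ cancel.
\end{proof}

\begin{cor}\label{reverse}
If $m_\tau(K)=0$ for all $\tau$, then $V_K$ has an automorphism $g$ that
reverses the form and satisfies $g_*\beta_K=-\beta_K$.
\end{cor}

\begin{proof}
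Matching the blocks of type $\tau$ with those of type $-\tau$ gives $g$ with
$g_*\beta_K^\circ=-\beta_K^\circ$. The function $g_*\beta_K+\beta_K$ is then
constant, and it vanishes at $\delta_1$. Put $A=A_K/P_K$ and
$A'=(A\oplus A)/\{(gv,-v):v\in V_K\}$. The two inclusions
$q_1,q_2\colon A\to A'$ satisfy $q_1g=q_2$ on $V_K$. So two copies of $M_K$,
marked by $q_1$ and $q_2$, have total invariant $\beta=0$. Proposition \ref{key}
gives $q_{1*}(\omega_K+g_*\omega_K)=0$, and $q_1$ is injective.
\end{proof}

\section{Completion of Theorem \ref{main}}

\noindent\textbf{Rigidity.}
It remains to restrict the automorphism $g$. For this we need measures that are
close to $\delta_1$ but are spread out by any multiplier independent of $t$.
They are constructed in the appendix.

\begin{prop}\label{riesz}
Let $E$ be a number field on which $t$ acts as multiplication by an element
$\alpha\in E^\times$ that is not a root of unity. Every weak neighborhood of
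$\delta_1$ contains a $t$--invariant probability measure $\nu$ on $\hat E$ with
the following properties.
\begin{enumerate}
\item If $u\in E^\times$ is multiplicatively independent of $\alpha$ and
$a\ne0$, then $\hat\nu(u^ka)\to0$ as $k\to\infty$.
\item Each nonzero element of $\C[E]$ is nonzero $\nu$--almost everywhere.
\end{enumerate}
\end{prop}

\begin{thm}\label{rigid}
Let $h$ be an automorphism of $V=V_K$ with $h_*\beta_K=\beta_K$. Let
$q\colon V\to E$ be a linear surjection onto a number field, under which $t$ and
$h$ become multiplication by $\alpha$ and $u$. Then $u^a=\alpha^b$ for some
$a\ge1$ and $b$.
\end{thm}

\begin{proof}
Suppose not, so that $u$ and $\alpha$ are multiplicatively independent. Let
$B=\ker q$. Choose an odd prime $p$, not dividing the leading coefficient of
$f$, such that $h$ lies in a compact subgroup of $GL(V\otimes\Q_p)$. There are
then integers $k_j\to\infty$ with $h^{k_j}\to1$ in that group.

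Let $x\colon A_K/P_K\to\Q_p$ be linear, and let $\mu\in\cM(V)$ be the
restriction of $\mu_x$. For $\nu$ as in Proposition \ref{riesz}, consider the
convolution $\lambda=\mu*q^*\nu$. It lies in $\cM(V)$. Indeed, if $\chi$ is tame
and $\xi\in\Z[V]$ has $\xi(1)=1$, then
$\psi\mapsto\xi(\chi\cdot(\psi\circ q))$ is an element of $\C[E]$ that is
nonzero at $\psi=1$. It is therefore nonzero $\nu$--almost everywhere.

The Fourier transform of $(h^{k_j})^*\lambda$ at $v\in V$ is
\[\hat\mu(h^{k_j}v)\,\hat\nu(u^{k_j}q(v)).\]
The first factor tends to $\hat\mu(v)$, because $\hat\mu$ is $p$--adically
continuous. The second is $1$ if $v\in B$ and tends to $0$ otherwise. So
$(h^{k_j})^*\lambda\to\mu^B$. Haar extension is continuous, so $\beta_K$ is
continuous on $\cM(V)$ by Proposition \ref{cont}. Its invariance under $h$ now
gives $\beta_K(\lambda)=\beta_K(\mu^B)$. Letting $\nu$ tend to $\delta_1$, we
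obtain
\[\beta_K(\mu)=\beta_K(\mu^B).\]
Thus the invariant of $M_K$ over $A_K/P_K$, evaluated at $\mu_x$, depends only
on $x|_B$. By Corollary \ref{support} the nonsingular form of $V$ lies in
$\Lambda^2B$. This is impossible, since $B\ne V$.
\end{proof}

\medskip\noindent\textbf{Conclusion.}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{hom}, $m_\tau(K)=0$ for all $\tau$. Let $g$ be given by
Corollary \ref{reverse}. Then $h=g^2$ preserves $\beta_K$. Every simple quotient
of the $\Q[t^{\pm1},g^{\pm1}]$--module $V_K$ is a number field, so by Theorem
\ref{rigid} a relation $g^{2a}=t^b$ with $a\ge1$ holds on it. Lemma \ref{simple}
shows that $V_K$, and hence $A_K$, is Witt equivalent to an orthogonal sum of
virtually amphicheiral forms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
The three irreducibility conditions say that none of $\alpha,-\alpha,-1$ is a
square in $\Q(\alpha)$. This excludes cyclotomic $f$: if $\alpha$ is a root of
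unity, then either $i\in\Q(\alpha)$ or one of $\pm\alpha$ has odd order. By
Lemma \ref{squares} and the preceding proof, $m_\tau(K)\ne0$ for some $\tau$. If
the exponent of $f$ is one, then $A_K$ is simple and $K$ has a single block, so
$m_\tau(K)=\pm1$.
\end{proof}

If $f(\pm t^2)$ is reducible, it has the form $\pm r(t)r(-t)$ with $r\in\Z[t]$,
and the leading coefficient of $f$ is a square up to sign. If $f$ has a real
root, then $i\notin\Q(\alpha)$. This gives the criterion stated after Corollary
\ref{poly}.

\begin{proof}[Proof of Corollary \ref{quad}]
Slice knots and negative amphicheiral knots have finite order. Conversely, let
$K$ have finite order, with $\Delta_K=nt^2-(2n+1)t+n$ and $n\ne0$. If $n<0$, the
roots are simple and lie on the unit circle, so the signature function of $K$ is
nonzero. Hence $n>0$. If $\Delta_K$ is reducible, then $n=k(k+1)$ and
$\Delta_K=(kt-k-1)((k+1)t-k)$ is the polynomial of a genus one ribbon knot.
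Otherwise $\Delta_K$ is irreducible with real roots, and Corollary \ref{poly}
gives $n=k^2$. This is the polynomial of the amphicheiral two--bridge knot with
Seifert matrix $\left(\begin{smallmatrix}k&1\\0&-k\end{smallmatrix}\right)$.
\end{proof}

\appendix
\section{Appendix: Riesz products on the dual of a number field}

We prove Proposition \ref{riesz}. The use of the product formula below is
modeled on specification arguments for toral automorphisms \cite{Ma}. The decay
of the Fourier coefficients is an analogue of the theorem of Senge and Straus
\cite{SS} on expansions in two bases. It rests on the unit equation theorem
\cite{E,ESS}: if $G\subset E^\times$ is a finitely generated group, then
$x_1+\cdots+x_r=1$ has only finitely many solutions in $G$ with no vanishing
nonempty subsum.

Fix a finite set $S\subset E$ containing $1$, and a number
$0<\varepsilon<1$. For a large integer $N$ put
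\[D=\{0\}\cup\{\pm\alpha^js:\ s\in S,\ 0\le j\le(1-\varepsilon)N\},\]
and let $rD$ be the set of sums of $r$ elements of $D$. The constants $C$ below
do not depend on $N$.

\begin{lemma}\label{digits}
If $N$ is large and $\sum_j\alpha^{jN}d_j=0$ is a finite sum with all
$d_j\in4N^2D$, then every $d_j$ is zero.
\end{lemma}

\begin{proof}
Otherwise we may assume that the sum begins with $d_0\ne0$. Put
\[d=\alpha^{-N}d_0=-\sum_{j\ge1}\alpha^{(j-1)N}d_j.\]
At each finite place $v$ where $\alpha$ is a unit and $S$ is integral,
$|d|_v\le1$. Consider the finitely many other places. If $|\alpha|_v<1$, the
second expression for $d$ gives $|d|_v\le CN^2$. If $|\alpha|_v\ge1$, the first
gives $|d|_v\le CN^2|\alpha|_v^{-\varepsilon N}$. By Kronecker's theorem
$|\alpha|_v>1$ for some $v$. For large $N$ this contradicts the product formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{riesz}]
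In a fixed rational basis of $E$, the elements of $N^2D$ have a common
denominator at most $e^{CN}$ and coordinates of size at most $e^{CN}$. So, after
enlarging $C$, we have $|N^2D|\le e^{CN}$. Hence there is an $r$ with
$1\le r<N^2$ and $|(r+1)D|\le e^{2C/N}|rD|$. Put $\Psi=rD$ and
$\Phi=\Psi-\Psi$. The trigonometric polynomial
\[W(\chi)=\frac1{|\Psi|}\Bigl|\sum_{a\in\Psi}\chi(a)\Bigr|^2\]
is nonnegative, with Fourier coefficients $w(a)=|\Psi\cap(\Psi+a)|/|\Psi|$.
These vanish outside $\Phi$, and $w(0)=1$. There is a $\vartheta<1$ such that
$w(a)\le\vartheta$ for all $a\ne0$. For $a\in D$, both $\Psi$ and $\Psi+a$ lie
in $(r+1)D$, so $w(a)\ge2-e^{2C/N}$.

By Lemma \ref{digits}, an element of $E$ has at most one finite expansion
$\sum\alpha^{jN}a_j$ with $a_j\in\Phi$. The products
$\prod_{|j|\le J}W(\chi\circ t^{jN})$ are therefore probability densities. As
$J\to\infty$ they converge weakly to a $t^N$--invariant measure, whose Fourier
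coefficient is $\prod w(a_j)$ at $\sum\alpha^{jN}a_j$, and zero at elements with
no such expansion. Let $\lambda$ be the average of its $N$ translates under
powers of $t$. Then $\lambda$ is $t$--invariant, $\hat\lambda\ge0$, and
\[\hat\lambda(s)\ge(1-\varepsilon)(2-e^{2C/N})\qquad(s\in S).\]
Let $\nu$ be the convolution of $d=[E:\Q]$ copies of $\lambda$. By choosing $S$,
$\varepsilon$ and $N$, in that order, we can place $\nu$ in any given
neighborhood of $\delta_1$.

Fix $\eta>0$. If $\hat\lambda(c)\ge\eta$, then $c$ is a sum of a bounded number
of terms $\alpha^jb$ with $b\in\Phi\setminus\{0\}$. Let $u$ be multiplicatively
independent of $\alpha$, let $a\ne0$, and suppose that $c=u^ka$, or that
$c=u^ka-u^la$ with $l\ne k$. Decompose the resulting relation into minimal
vanishing subsums. The one containing $u^ka$ must also contain a term
$\alpha^jb$. By the unit equation theorem, $u^{-k}\alpha^j$ lies in a finite
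set. By independence, $k$ is bounded. Since $\hat\nu=\hat\lambda^d$, this proves
(1). It also shows that $\hat\lambda((u^k-u^l)a)\ge\eta$ for only finitely many
pairs with $k\ne l$.

Take $u$ to be a rational prime at all of whose places $\alpha$ is a unit. It is
independent of $\alpha$. The probability that two independent
$\lambda$--random characters agree at $a\ne0$ is at most
\[\frac1{n^2}\sum_{k,l=1}^n\hat\lambda((u^k-u^l)a)^2,\]
which tends to zero as $n\to\infty$. So the distribution of $\chi(a)$ under
$\lambda$ has no atoms.

To prove (2), note that an element of $\C[E]$ is supported on a lattice
$\Z^d\subset E$. Restrict all characters to this lattice, so that our measures
live in the algebraic torus $(\C^\times)^d$. We have just shown that $\lambda$
vanishes on each coset of a proper algebraic subgroup. For a probability measure
$\kappa$, let $e(\kappa)$ be the least dimension of an irreducible subvariety of
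positive measure. We claim that $e(\kappa*\lambda)>e(\kappa)$ if $e(\kappa)<d$.

Let $Z$ be irreducible of dimension at most $e(\kappa)$. Distinct translates of
$Z$ meet in sets of $\kappa$--measure zero, so only countably many of them have
positive measure. The set of $y$ with $\kappa(y^{-1}Z)>0$ is thus a countable
union of cosets of the stabilizer of $Z$, which is a proper algebraic subgroup.
Hence
\[(\kappa*\lambda)(Z)=\int\kappa(y^{-1}Z)\,d\lambda(y)=0,\]
proving the claim. Starting from $\kappa=\delta_1$ we obtain $e(\nu)=d$, which
is (2).
\end{proof}

\end{document}
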